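\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ddc}{dd^c}
\newcommand{\dc}{d^c}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\FS}{\mathrm{FS}}

\title[Diameter estimates on varieties of given degree]{Optimal diameter estimates for K\"ahler metrics on varieties of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove diameter and volume non-collapsing estimates for singular K\"ahler metrics with $L^p$ density, in which the underlying variety enters only through its dimension and its volume in an ambient space. On a projective variety of dimension $n$ and degree $d$, a metric of mass $A$ whose normalized density has $L^p$-norm $B$ satisfies $\diam^2\le C(n)\frac{p}{p-1}\,d\,A\log(2B)$. Both estimates are optimal up to a dimensional constant. They improve a theorem of Nguyen and Vu and need no assumption on the singularity type. They also hold along degenerations with reducible or non-reduced limit, where the uniform $L^2$ Sobolev inequalities can fail.
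\end{abstract}

\maketitle

\noindent {\bf Classification AMS 2020}: 32U15, 32Q15, 32W20, 53C23.

\smallskip
\noindent {\bf Keywords:} diameter, non-collapsing, closed positive current, degeneration, Skoda integrability, prescribed singularity.

\section{Introduction}

An integral bound on the volume form of a K\"ahler metric controls its diameter and the volume of its balls, with no information on the curvature. This theory was developed by Guo, Phong, Song and Sturm \cite{GPSS1,GPSS2}, and a non-degeneracy hypothesis in their first results was removed in \cite{GPSS3,GT,Vu}. Its main use is to extract Gromov-Hausdorff limits from degenerating families of metrics.

Nguyen and Vu \cite[Theorem 1.1]{NV} extended the theory to big cohomology classes. They fix a compact K\"ahler manifold $(X,\omega_X)$ of dimension $n$ and consider currents with minimal singularities which are K\"ahler forms on a Zariski open set. If the mass and the $L^p$-norm of the normalized volume density are bounded, then the diameter is bounded, and a ball of radius $r$ has normalized volume at least $c_\varepsilon r^{2n+\varepsilon}$. For smooth K\"ahler forms, this rate was improved to $r^{2n}|\log r|^{-2n-\varepsilon}$ by W.~Zhang and Y.~Zhang \cite{ZZ1}, and the sharp rate $r^{2n}|\log r|^{-n}$ appears in \cite{Gr}. The optimal exponent under an entropy bound is found in \cite{ZZ2}, and local estimates in big classes are proved in \cite{DNV}.

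The constants in \cite{NV} depend on $(X,\omega_X)$ through Skoda's integrability theorem for sup-normalized quasi-plurisubharmonic functions. This matters as soon as the manifold itself degenerates. The family versions in \cite{GT}, \cite[Theorem 1.5]{NV} and \cite{ZZ1} rest on the uniform Skoda estimate of \cite{DGG}, and they assume that the central fiber is reduced and irreducible. When the central fiber is reducible, the Laplacian has small eigenvalues (see \cite{Cao}), and the Sobolev inequalities from which the geometric estimates are deduced become false (see Proposition \ref{prop-failure}).

We show that the geometric estimates nevertheless hold in every degeneration, and we determine their exact order of dependence on the volume of the variety and on the other data. We first describe the setting. We normalize $\ddc=\frac{i}{2\pi}\partial\bar\partial$, so that $\omega_\FS=\ddc\log|z|^2$ has volume $1$ on $\PP^N$.

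Let $Z$ be a reduced complex space with a Hermitian metric $\omega_Z$, and let $K\subset Z$ be compact. We call a constant \emph{structural} if it depends only on $n$ and $(Z,\omega_Z,K)$, and if it depends \emph{only on $n$} when $(Z,\omega_Z)=(\PP^N,\omega_\FS)$. Throughout the paper, $X$ is any compact connected K\"ahler manifold of dimension $n\ge1$, and $\Phi:X\to Z$ is any holomorphic map with image in $K$ such that
\[
\omega_X:=\Phi^*\omega_Z \ \text{ is closed}\qquad\text{and}\qquad V_X:=\int_X\omega_X^n>0 .
\]
Closedness is automatic if $\omega_Z$ is K\"ahler. The setting of \cite[Theorem 1.1]{NV} is $Z=K=X$. One can also take for $X$ a desingularization of an irreducible subvariety of $\PP^N$, and then $V_X$ is the degree of that subvariety. Structural constants do not depend on $X$ or $\Phi$.

Let $\W(X)$ be the set of closed positive $(1,1)$-currents $T$ on $X$ which are smooth K\"ahler forms on an open set $U_T$ with pluripolar complement, for instance a dense Zariski open set. Nothing is assumed about the singularities of $T$ on $X\setminus U_T$. The volume $V_T:=\int_{U_T}T^n$ is finite and the class of $T$ is big \cite{BEGZ}. Put
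\[
A_T:=\int_XT\wedge\omega_X^{n-1},\qquad \nu_X:=\frac{\omega_X^n}{V_X},\qquad \mu_T:=\frac{\mathbf 1_{U_T}T^n}{V_T}=f_T\,\nu_X .
\]
Both $\mu_T$ and $\nu_X$ are probability measures, so $\|f_T\|_{L^p(\nu_X)}\ge1$. The Riemannian metric of $T$ is normalized by $|\nabla u|^2T^n=n\,du\wedge\dc u\wedge T^{n-1}$. We write $(\widehat X,d_T)$ for the metric completion of the connected manifold $U_T$, and $B_T(x,r)$ for its open balls.

\begin{theorem}\label{thm-main}
There is a structural constant $C$ with the following property. Let $p>1$, and let $T\in\W(X)$ satisfy $A_T\le A$ and $\|f_T\|_{L^p(\nu_X)}\le B$. Put
\[
R:=\frac{p}{p-1}\,V_X\,A .
\]
Then
\begin{equation}\label{eq-main}
\diam(\widehat X,d_T)^2\le CR\log(2B)\qquad\text{and}\qquad
\mu_T\big(B_T(x,r)\big)\ge\bigg(\frac{r^2}{CR\log(2+BR/r^2)}\bigg)^{n}
\end{equation}
for all $x\in\widehat X$ and $0<r\le\diam(\widehat X,d_T)$.
\end{theorem}

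On a fixed manifold, this removes the hypothesis of minimal singularities from \cite[Theorem 1.1]{NV} and gives the rate of \cite{Gr} for all of $\W(X)$. The main novelty is that $X$ enters only through the factor $V_X$. We deduce Theorem \ref{thm-main} from a Sobolev inequality in which the gradient is measured in $L^s$ with $s>2$. For $n=1$, the exponent $\frac{2n}{n-1}$ is read as $\infty$.

\begin{theorem}\label{thm-sobolev}
There is a structural constant $C$ such that, for $T,R,B$ as in Theorem \ref{thm-main} and every $s\in(2,\infty)$,
\[
\|u-\overline u\|^2_{L^{\frac{2n}{n-1}}(\mu_T)}\le CR\,\frac{s}{s-2}\,B^{1-\frac2s}\,\|\nabla u\|^2_{L^s(\mu_T)}
\]
for all locally Lipschitz functions $u$ on $U_T$ with $|\nabla u|\in L^s(\mu_T)$. Here $\overline u:=\int u\,d\mu_T$.
\end{theorem}

The range $s>2$ is the best possible. For $s=2$, even the Poincar\'e inequality fails to be uniform in $X$, by Proposition \ref{prop-failure}. Thus Theorem \ref{thm-sobolev} does not contain the inequalities of \cite[Theorem 1.2]{NV} on a fixed manifold, but replaces them when the manifold varies. The next result shows that \eqref{eq-main} is optimal in $V_X,p,B$ and $r$ simultaneously. Optimality in $A$ follows by rescaling $T$.

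\begin{theorem}\label{thm-optimal}
For every $n\ge1$ there is a constant $C=C(n)$ with the following property. Let $m\ge1$ be an integer, and let $p>1$, $B\ge1$, $0<v\le1$. Then there exist a submanifold $X\subset\PP^{4n-1}$ of dimension $n$ and degree $2nm$, a current $T\in\W(X)$ with $A_T\le2$ and $\|f_T\|_{L^p(\nu_X)}\le CB$, and a ball $B_T(x,r)$ with $r\le\diam(\widehat X,d_T)$, such that
\[
\mu_T\big(B_T(x,r)\big)\le v\qquad\text{and}\qquad r^2\ge C^{-1}\frac{p}{p-1}\,m\,v^{1/n}\log\frac{2B}{v}\cdot
\]
For $v=1$, one can take $T$ to be a smooth K\"ahler form.
\end{theorem}

Theorem \ref{thm-main} gives a compactness statement in which the variety is allowed to vary.

\begin{corollary}\label{cor-GH}
Fix $n,d,A,B$ and $p>1$. Let $X$ run over the projective desingularizations of irreducible $n$-dimensional varieties of degree at most $d$ in projective spaces of any dimension. Let $T$ run over the currents in $\W(X)$ with $A_T\le A$ and $\|f_T\|_{L^p(\nu_X)}\le B$. Then the spaces $(\widehat X,d_T)$ are compact, and they form a precompact set for the Gromov-Hausdorff topology.
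\end{corollary}

It also gives the family version over a base of any dimension, with no condition on the degenerate fibers.

\begin{corollary}\label{cor-family}
Let $\pi:\mathcal X\to S$ be a proper holomorphic map from a reduced K\"ahler space $(\mathcal X,\omega_{\mathcal X})$ to a complex space. Let $S^\circ\Subset S$ be a smooth connected open set over which $\pi$ is a submersion with connected $n$-dimensional fibers $X_t$, and endow $X_t$ with $\omega_{\mathcal X}|_{X_t}$. Given $A,B$ and $p>1$, there is a constant $C$ such that
\[
\diam(\widehat X_t,d_T)\le C\qquad\text{and}\qquad\mu_T\big(B_T(x,r)\big)\ge\frac{r^{2n}}{C|\log r|^n}
\]
for all $t\in S^\circ$, all $T\in\W(X_t)$ with $A_T\le A$ and $\|f_T\|_{L^p(\nu_{X_t})}\le B$, all $x\in\widehat X_t$ and $0<r\le1/2$.
\end{corollary}

Weaker integrability conditions on $f_T$ are treated in Section \ref{sec-entropy}.

Let us explain the proof. When $X$ is close to a reducible variety, a potential $\psi$ with $T+\ddc\psi\ge0$ can be close to very different constants on the different components. Hence $\psi-\sup\psi$ is not uniformly bounded in any norm. For semistable degenerations, Y.~Li \cite{Li} recovers a Skoda inequality by dividing the K\"ahler form by $|\log|t||$, but we cannot afford this loss. Our first step is to show that $\psi$ is exponentially concentrated near a set of $O(V_X)$ real numbers, whose mutual distances are not controlled (Theorem \ref{thm-skoda}). The proof starts from Skoda's combination of the Lelong-Jensen formula with Jensen's inequality \cite{Sk}, see also \cite{Ze,DGG}. We apply it to the pieces of $\psi$ lying between consecutive quantiles.

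The second step is to use such a potential without knowing its oscillation. As in \cite{GPSS1}, we solve an auxiliary Monge-Amp\`ere equation and apply the arithmetic-geometric mean inequality. The equation is solved in the singularity class of $T$, by the work of Darvas, Di Nezza and Lu \cite{DDL1,DDL2}, which is also used in \cite{NV}. We then integrate by parts against a bounded increasing function of $\psi$ whose derivative is concentrated near the finite set found above. Test functions of this kind are used for Green's function in \cite{GPSS1}, and the reduction by a median is also used in \cite{GSS}. We need no Green's function, no uniform $L^\infty$-estimate and no approximation of $T$.

\section{Uniform estimates for \texorpdfstring{$T$}{T}-psh functions}\label{sec-skoda}

Given a closed positive $(1,1)$-current $T$, we say that $\psi\in L^1(X)$ is \emph{$T$-psh} if $T+\ddc\psi\ge0$. Unlike \cite{NV}, we do not ask $\psi$ to be bounded above. Unless otherwise stated, $C$ denotes a structural constant which may change from line to line. The goal of this section is the following result.

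\begin{theorem}\label{thm-skoda}
There are structural constants $\alpha,C>0$ with the following property. Let $A>0$, let $T$ be a closed positive $(1,1)$-current on $X$ with $\int_XT\wedge\omega_X^{n-1}\le A$, and let $\psi$ be $T$-psh. Then there is a non-empty finite set $\Sigma\subset\R$ such that
\[
\#\Sigma\le CV_X\qquad\text{and}\qquad\int_X\exp\Big(\frac{\alpha}{A}\dist(\psi,\Sigma)\Big)\,d\nu_X\le C .
\]
\end{theorem}

The ambient space is used only through the next lemma.

\begin{lemma}\label{lem-kernel}
There exist a structural constant $\Lambda\ge1$, a symmetric Borel function $\varrho:X\times X\to[0,1]$, and smooth functions $G_{x,\delta}$ on $X$, for $x\in X$ and $0<\delta\le1$, with the following properties. Put $\varrho_{x,\delta}:=\max\{\varrho(x,\cdot),\delta\}$ and $\omega_{x,\delta}:=\omega_X+\ddc G_{x,\delta}$. Then
\begin{itemize}
\item[(i)] $\log\varrho_{x,\delta}\le G_{x,\delta}\le0$;
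\item[(ii)] $0\le\omega_{x,\delta}\le\Lambda\varrho_{x,\delta}^{-2}\,\omega_X$;
\item[(iii)] $\omega_{x,\delta}\ge\Lambda^{-1}\delta^{-2}\omega_X$ on $\{\varrho(x,\cdot)\le\delta\}$;
\item[(iv)] if $\omega_X$ is positive definite at $x$, then for all small $\delta$ the set $\{\varrho(x,\cdot)\le\delta\}$ contains the $\omega_X$-geodesic ball of center $x$ and radius $\delta/\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $(Z,\omega_Z)=(\PP^N,\omega_\FS)$. It suffices to construct the functions on $\PP^N$ and to pull them back by $\Phi$. Put $\varrho([x],[y]):=|x\wedge y|/(|x||y|)$. This is at most the Fubini-Study distance, which gives (iv). Let $g$ be the linear map equal to $\delta$ on the line $\CC x$ and to the identity on its orthogonal complement. Put $G_{x,\delta}([y]):=\log(|gy|/|y|)$. For $|y|=1$ we have $|gy|^2=\varrho^2+\delta^2(1-\varrho^2)$, hence
\[
\varrho_{x,\delta}^2\le|gy|^2\le\min\{1,2\varrho_{x,\delta}^2\}.
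\]
This gives (i). We have $\omega_{x,\delta}=\frac12(\omega_\FS+g^*\omega_\FS)$. In the direction of a unit vector $e\perp y$, the ratio of $g^*\omega_\FS$ to $\omega_\FS$ is $|gy\wedge ge|^2/|gy|^4$, and $\delta\le|gy\wedge ge|\le|gy|$. So (ii) and (iii) hold with $\Lambda=8$.

In general, choose finitely many open sets $Z_i\subset Z$ and closed embeddings $\iota_i$ of $Z_i$ into Euclidean balls of center $0$ and radius $4$. We arrange that the sets $\{|\iota_i|<1\}$ cover $K$ and that $C^{-1}\omega_Z\le\ddc|\iota_i|^2\le C\omega_Z$ on $Z_i$. For $a,b\in Z$, put $\varrho_i(a,b):=\min\{1,|\iota_i(a)-\iota_i(b)|\}$ if both points lie in $\{|\iota_i|\le3\}$, and $\varrho_i(a,b):=1$ otherwise. There is a constant $C_0\ge1$ such that
\begin{equation}\label{eq-charts}
\varrho_i(a,b)\le C_0\,\varrho_j(a,b)\qquad\text{for all $i,j$, all $a\in\{|\iota_i|\le1\}$ and all $b\in Z$.}
\end{equation}
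Otherwise we would have $\varrho_j(a_k,b_k)/\varrho_i(a_k,b_k)\to0$ along some sequences. After extraction, $a_k$ and $b_k$ would converge to the same point $a\in\{|\iota_i|\le1\}\cap\{|\iota_j|\le3\}$. This is impossible, because $\iota_i\circ\iota_j^{-1}$ extends holomorphically near $\iota_j(a)$ and is therefore Lipschitz there.

Put $\varrho(x,y):=\min_i\varrho_i(\Phi(x),\Phi(y))$. Given $x$, choose $i$ with $|\iota_i(\Phi(x))|<1$, and put $z:=\iota_i\circ\Phi-\iota_i(\Phi(x))$. Then $\varrho(x,\cdot)\le|z|$, which gives (iv). Fix a smooth function $0\le\xi\le1$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. For a constant $0<\kappa\le1/2$, define
\[
G_{x,\delta}:=\kappa\,\xi(|z|)\,\ell_\delta(z),\qquad\ell_\delta(z):=\log\big((1-\delta^2)|z|^2+\delta^2\big),
\]
and extend it by zero to $X$. Property (i) holds as before. On $\{|z|\le1\}$ we have
\[
\frac{(1-\delta^2)\delta^2}{(|z|^2+\delta^2)^2}\,\ddc|z|^2\le\ddc\ell_\delta\le\frac{\ddc|z|^2}{\max\{|z|,\delta\}^2},
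\]
and $\ell_\delta$ is bounded in $\mathcal C^2$ on $\{1/2\le|z|\le1\}$, uniformly in $\delta$. Hence, for a small structural $\kappa$, we get $\omega_{x,\delta}\ge\omega_X/2$ and (ii). This lower bound gives (iii) for $\delta\ge1/(2C_0)$. For smaller $\delta$, \eqref{eq-charts} shows that $|z|\le C_0\delta<1/2$ on $\{\varrho(x,\cdot)\le\delta\}$, and (iii) follows from the lower bound for $\ddc\ell_\delta$.
\end{proof}

In the next statement the measure $\omega_X^n$ is not normalized, and the constants do not depend on $V_X$.

\begin{proposition}\label{prop-small}
There are structural constants $c,C>0$ such that $V_X\ge c$ and the following holds. Let $w\in L^1(X)$ be non-negative, with $\ddc w\ge-S$ for a closed positive $(1,1)$-current $S$. Assume that
\[
\int_XS\wedge\omega_X^{n-1}\le1\qquad\text{and}\qquad\int_{\{w>0\}}\omega_X^n\le\frac c2\cdot
\]
Then $\int_{\{w>0\}}e^{cw/n}\,\omega_X^n\le C$.
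\end{proposition}

\begin{proof}
The form $\omega_X$ is positive definite outside a proper analytic subset. By Lemma \ref{lem-kernel}(iv) and Lebesgue's differentiation theorem, there is $c=c(n,\Lambda)>0$ such that every non-negative $w\in L^1(X)$ satisfies
\begin{equation}\label{eq-lebesgue}
c\,w(x)\le\liminf_{\delta\to0}\ \Lambda^{-n}\delta^{-2n}\int_{\{\varrho(x,\cdot)\le\delta\}}w\,\omega_X^n\qquad\text{for almost every }x.
\end{equation}
Taking $w=1$ and using (iii), we get $c\le\int_X\omega_{x,\delta}^n=V_X$.

Let now $w$ and $S$ be as in the statement. Adding a multiple of $\omega_X$ to $S$, we may assume that $\int_XS\wedge\omega_X^{n-1}=1$. Put
\[
M:=\int_Xw\,\omega_X^n,\qquad\Theta_{x,\delta}:=\sum_{k=0}^{n-1}\omega_{x,\delta}^k\wedge\omega_X^{n-1-k}.
\]
By Stokes' theorem, the positive measure $S\wedge\Theta_{x,\delta}$ has mass $n$. We have $\omega_{x,\delta}^n=\omega_X^n+\ddc G_{x,\delta}\wedge\Theta_{x,\delta}$ and $G_{x,\delta}\le0$. So (iii) and an integration by parts give
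\begin{equation}\label{eq-LJ}
\Lambda^{-n}\delta^{-2n}\int_{\{\varrho(x,\cdot)\le\delta\}}w\,\omega_X^n\le\int_Xw\,\omega_{x,\delta}^n\le M+\int_X(-G_{x,\delta})\,S\wedge\Theta_{x,\delta}.
\end{equation}
We use this inequality twice.

First, since $-G_{x,\delta}\le|\log\delta|$, we obtain
\[
\int_{\{\varrho(x,\cdot)\le\delta\}}w\,\omega_X^n\le\Lambda^n\delta^{2n}\big(M+n|\log\delta|\big)
\]
for all $x$ and $\delta$. Summing over $\delta=2^{-k}$, $k\ge0$, we find
\begin{equation}\label{eq-riesz}
\int_X\varrho(y,\cdot)^{1-2n}\,w\,\omega_X^n\le C(M+1)\qquad\text{for every }y\in X.
\end{equation}

Second, Jensen's inequality together with (i) and (ii) gives
\[
\exp\Big(\frac1n\int_X(-G_{x,\delta})\,S\wedge\Theta_{x,\delta}\Big)\le\frac1n\int_X\varrho_{x,\delta}^{-1}\,S\wedge\Theta_{x,\delta}\le\Lambda^{n-1}\int_X\varrho(x,\cdot)^{1-2n}\,S\wedge\omega_X^{n-1}.
\]
By \eqref{eq-lebesgue} and \eqref{eq-LJ}, the right-hand side is at least $e^{(cw(x)-M)/n}$ for almost every $x$. We integrate in $x$ against the measure $w\,\omega_X^n$. Tonelli's theorem, the symmetry of $\varrho$ and \eqref{eq-riesz} yield
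\begin{equation}\label{eq-wexp}
\int_Xw\,e^{(cw-M)/n}\,\omega_X^n\le C(M+1).
\end{equation}

It remains to bound $M$. Since $e^t\ge t$, \eqref{eq-wexp} gives $c\int_Xw^2\omega_X^n\le M^2+C(M+1)$. On the other hand, $M^2\le\frac c2\int_Xw^2\omega_X^n$ by the Cauchy-Schwarz inequality and the assumption on $\{w>0\}$. Hence $M^2\le C(M+1)$, and $M\le C$. The proposition now follows from \eqref{eq-wexp} on $\{w\ge1\}$, and from the volume bound on $\{0<w<1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-skoda}]
Let $c$ be as in Proposition \ref{prop-small} and put $k:=\lceil2V_X/c\rceil$. Then $2\le k\le3V_X/c$. Let $\Sigma$ be the set of the numbers
\[
t_j:=\inf\{t\in\R:\ \nu_X(\psi\le t)\ge j/k\},\qquad1\le j\le k-1 .
\]
We have $\nu_X(\psi<t_j)\le j/k\le\nu_X(\psi\le t_j)$. So, for each of the at most $k$ connected components $I$ of $\R\setminus\Sigma$, the set $\{\psi\in I\}$ has $\omega_X^n$-measure at most $V_X/k\le c/2$.

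For $a\in\R$, the current $T_a:=T+\ddc(\psi-a)_+$ is positive. Indeed, if $T=\ddc\varphi$ locally, then $T_a=\ddc\max\{\varphi+\psi-a,\varphi\}$. Put $w_I:=\mathbf 1_{\{\psi\in I\}}\dist(\psi,\Sigma)$. If $I=(a,b)$ is bounded, then
\[
w_I=(\psi-a)_+-2\Big(\psi-\frac{a+b}2\Big)_++(\psi-b)_+,\qquad\ddc w_I=T_a-2T_{(a+b)/2}+T_b .
\]
If $I=(a,\infty)$, then $\ddc w_I=T_a-T$. If $I=(-\infty,b)$, then $\ddc w_I=T_b-(T+\ddc\psi)$. In each case $\ddc w_I\ge-2S_I$, where $S_I$ is a closed positive current cohomologous to $T$. Thus Proposition \ref{prop-small} applies to $w_I/(2A)$. With $\alpha:=c/(2n)$, summation over $I$ gives
\[
\int_X\exp\Big(\frac\alpha A\dist(\psi,\Sigma)\Big)\,\omega_X^n\le V_X+kC\le C'V_X ,
\]
where the term $V_X$ accounts for the set $\{\psi\in\Sigma\}$.
\end{proof}

\section{Auxiliary potentials with prescribed singularities}\label{sec-potentials}

Fix $T\in\W(X)$, and write $U=U_T$, $\mu=\mu_T$ and $T=\theta+\ddc\varphi$ with $\theta$ smooth. For a $\theta$-psh function $u$, let $\theta_u^n$ be the non-pluripolar product of $\theta_u:=\theta+\ddc u$. Non-pluripolar products have finite mass on a compact K\"ahler manifold \cite[Proposition 1.6]{BEGZ}. In particular, $T^{n-1}$ has finite mass on $U$, and $\int_X\theta_\varphi^n=V_T>0$. Let $P_\theta(h)$ denote the largest $\theta$-psh function below $h$. We use three known results.

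\begin{itemize}
\item[(a)] The envelope $\phi:=\big(\lim_{k\to\infty}P_\theta(\min\{\varphi+k,0\})\big)^*$ is a model potential. It satisfies $\phi\ge\varphi-\sup_X\varphi$ and $\int_X\theta_\phi^n=V_T$ \cite{DDL1}. If $\sigma$ is a positive measure of mass $V_T$ with bounded density with respect to a volume form, then there is a $\theta$-psh function $u$ with $\theta_u^n=\sigma$ and $u-\phi$ bounded \cite[Theorem A]{DDL2}.
\item[(b)] If $u$ is $\theta$-psh, $u-\varphi$ is bounded below and $\int_X\theta_u^n=\int_X\theta_\varphi^n>0$, then $P_\theta(\min\{\varphi+k,u\})$ increases to $u$ almost everywhere as $k\to\infty$ \cite[Theorem 1.3]{DDL1}.
\item[(c)] If $u$ is $\theta$-psh and locally bounded on $U$, and $\theta_u^n\ge g^nT^n$ on $U$ with $g\ge0$, then $\theta_u\wedge T^{n-1}\ge g\,T^n$ on $U$. This is a case of the mixed Monge-Amp\`ere inequality \cite{Di}.
\end{itemize}

A bounded $T$-psh function $\psi$ is quasi-psh on $U$, after modification on a null set. Hence it lies in $W^{1,2}_{\rm loc}(U)$, and
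\[
m_\psi:=V_T^{-1}(T+\ddc\psi)\wedge T^{n-1}
\]
is a positive measure on $U$ which does not charge pluripolar sets \cite{BT}.

\begin{lemma}\label{lem-potential}
Let $g\ge0$ be continuous with compact support in $U$, and assume that $\int g^nd\mu=1$. Then there are bounded $T$-psh functions $\psi_k$ such that
\[
\liminf_{k\to\infty}\int_U\zeta\,dm_{\psi_k}\ge\int_U\zeta g\,d\mu
\]
for every continuous function $\zeta\ge0$ on $U$.
\end{lemma}

\begin{proof}
By (a), there is a $\theta$-psh function $u$ with $\theta_u^n=g^nT^n$. Adding a constant, we may assume that $u\ge\varphi$. Then $u$ is locally bounded on $U$, and $\theta_u\wedge T^{n-1}\ge gT^n$ there by (c). For $k\ge0$, put $u_k:=P_\theta(\min\{\varphi+k,u\})$. We have $\varphi\le u_k\le\varphi+k$, so $\psi_k:=u_k-\varphi$ is a bounded $T$-psh function. By (b), $u_k\to u$ in $L^1(X)$. Since $T$ is smooth on $U$, the measures $m_{\psi_k}$ converge weakly on $U$ to $V_T^{-1}\theta_u\wedge T^{n-1}\ge g\mu$. The lemma follows.
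\end{proof}

The boundedness of $\psi_k$ is only used qualitatively. It allows us to integrate by parts on $U$, by means of the following standard cut-off functions.

\begin{lemma}\label{lem-cutoff}
There are Lipschitz functions $0\le\eta_j\le1$ with compact support in $U$ such that $\eta_j\to1$ outside a pluripolar set and $\int|\nabla\eta_j|^2d\mu\to0$.
\end{lemma}

\begin{proof}
Let $\omega_0$ be a K\"ahler form on $X$. By \cite{GZ}, there is an $\omega_0$-psh function $\gamma\le-1$ equal to $-\infty$ on $X\setminus U$. It is the decreasing limit of smooth $\omega_0$-psh functions $\gamma_j$, see \cite{BK}. Since $X$ and $X\setminus U$ are compact, we can pass to a subsequence such that $\gamma_j\le0$ on $X$ and $\gamma_j<-j$ on $X\setminus U$. Put $\eta_j:=\max\{1+\gamma_j/j,0\}$. Then $\eta_j\to1$ on $\{\gamma>-\infty\}$ and $\ddc\eta_j\ge-\omega_0/j$. Therefore
\[
\int_Ud\eta_j\wedge\dc\eta_j\wedge T^{n-1}=-\int_U\eta_j\,\ddc\eta_j\wedge T^{n-1}\le\frac1j\int_U\omega_0\wedge T^{n-1}\longrightarrow0.\qedhere
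\]
\end{proof}

The next inequality takes the place of an oscillation bound for $\psi$.

\begin{proposition}\label{prop-hardy}
Let $\psi$ be a bounded $T$-psh function, let $h>0$ be a continuous function on $\R$ with $\int_\R h=1$, and let $0<\varepsilon\le1$. Then
\[
\int_U\chi^2\,dm_\psi\le(1+\varepsilon)\int_U\chi^2\,d\mu+\frac{4}{n\varepsilon}\int_U\frac{|\nabla\chi|^2}{h(\psi)}\,d\mu
\]
for every bounded locally Lipschitz function $\chi$ on $U$ with $|\nabla\chi|\in L^2(\mu)$.
\end{proposition}

\begin{proof}
For $\zeta\in W^{1,2}(U)$ with compact support, put
\[
\mathcal L(\zeta):=\int\zeta\,d\mu-\frac1n\int\langle\nabla\zeta,\nabla\psi\rangle\,d\mu .
\]
If $\zeta$ is Lipschitz, then $\mathcal L(\zeta)=\int\zeta\,dm_\psi$. By approximation, $\mathcal L(\zeta)\ge0$ whenever $\zeta\ge0$.

Assume first that $\chi$ has compact support. Put $H(t):=\int_{-\infty}^th\in[0,1]$. Since $\mathcal L(\chi^2H(\psi))\ge0$, we have
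\begin{align*}
\int\chi^2dm_\psi&\le\mathcal L\big(\chi^2(1+\varepsilon H(\psi))\big)\\
&\le(1+\varepsilon)\int\chi^2d\mu+\frac1n\int\Big(4|\chi||\nabla\chi||\nabla\psi|-\varepsilon h(\psi)\chi^2|\nabla\psi|^2\Big)d\mu .
\end{align*}
The last integrand is at most $4|\nabla\chi|^2/(\varepsilon h(\psi))$, which proves the claim in this case.

In general, apply this to $\eta_j\chi$, with $\eta_j$ given by Lemma \ref{lem-cutoff}. The weight $1/h(\psi)$ is bounded, and $\nabla(\eta_j\chi)\to\nabla\chi$ in $L^2(\mu)$, so the right-hand side converges. On the left we use Fatou's lemma, since $\eta_j\to1$ almost everywhere for $m_\psi$.
\end{proof}

\section{Sobolev inequalities for big cohomology classes}\label{sec-sobolev}

We keep the notation of Section \ref{sec-potentials} and assume that $A_T\le A$. We write $\|\cdot\|_q$ for the norm of $L^q(\mu)$, and $2^*:=2n/(n-1)$. The following weighted inequality requires no assumption on $f_T$.

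\begin{proposition}\label{prop-weighted}
Let $\chi$ be a bounded locally Lipschitz function on $U$ with $|\nabla\chi|\in L^2(\mu)$ and $\mu(\chi\ne0)\le1/2$. Then there is a Borel function $D\ge0$ on $X$ with $\int_Xe^Dd\nu_X\le C$ such that
\begin{equation}\label{eq-weighted}
\|\chi\|_{2^*}^2\le CV_XA\int_U\frac{|\nabla\chi|^2}{\kappa(D)}\,d\mu
\end{equation}
for every continuous function $\kappa>0$ on $[0,\infty)$ with $\int_0^\infty\kappa=1$.
\end{proposition}

\begin{proof}
Put $Y:=\|\chi\|_{2^*}^2=\|\chi^2\|_{n/(n-1)}$. This number is finite, and we may assume that it is positive. Fix $\varepsilon=\varepsilon(n)>0$ with $(1+\varepsilon)2^{-1/n}\le1-2\varepsilon$. By duality, there is a continuous $g\ge0$ with compact support in $U$ such that $\|g\|_n=1$ and $\int\chi^2g\,d\mu>(1-\varepsilon)Y$. By Lemma \ref{lem-potential}, there is a bounded $T$-psh function $\psi$ with $\int\chi^2dm_\psi>(1-\varepsilon)Y$. H\"older's inequality gives $\int\chi^2d\mu\le2^{-1/n}Y$. Hence Proposition \ref{prop-hardy} yields
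\begin{equation}\label{eq-Y}
Y\le\frac4{n\varepsilon^2}\int_U\frac{|\nabla\chi|^2}{h(\psi)}\,d\mu
\end{equation}
for every continuous probability density $h>0$ on $\R$.

Let $\alpha$ and $\Sigma$ be given by Theorem \ref{thm-skoda} for $\psi$, and put $D:=\alpha A^{-1}\dist(\psi,\Sigma)$. Given $\kappa$, choose
\[
h(t):=\frac{\alpha}{2A\,\#\Sigma}\sum_{a\in\Sigma}\kappa\Big(\frac{\alpha|t-a|}{A}\Big).
\]
Then $\int_\R h=1$. Keeping only the term of a point of $\Sigma$ nearest to $\psi$, we get $h(\psi)\ge\kappa(D)/(CV_XA)$. So \eqref{eq-Y} implies \eqref{eq-weighted}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sobolev}]
Put $p':=p/(p-1)$ and $\lambda:=s/(s-2)$, so that $2/s+1/\lambda=1$. Let $\chi$ and $D$ be as in Proposition \ref{prop-weighted}, and take $\kappa(t):=(\lambda p')^{-1}e^{-t/(\lambda p')}$. Two applications of H\"older's inequality give
\[
\int|\nabla\chi|^2e^{D/(\lambda p')}d\mu\le\|\nabla\chi\|_s^2\Big(\int_Xe^{D/p'}f_T\,d\nu_X\Big)^{1/\lambda}\le CB^{1/\lambda}\|\nabla\chi\|_s^2 .
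\]
Therefore
\begin{equation}\label{eq-half}
\|\chi\|_{2^*}^2\le CR\,\lambda B^{1/\lambda}\,\|\nabla\chi\|_s^2 .
\end{equation}
Let $a$ be a median of $u$ for $\mu$. We apply \eqref{eq-half} to $\min\{(u-a)_+,j\}$ and to $\min\{(a-u)_+,j\}$, and let $j\to\infty$. This gives the required bound for $\|u-a\|_{2^*}$. In particular $u$ is integrable, and $\|u-\overline u\|_{2^*}\le2\|u-a\|_{2^*}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix $x\in\widehat X$ and $r>0$, and put $v:=\mu(B_T(x,r))$. Assume first that $v\le1/2$. We claim that
\begin{equation}\label{eq-implicit}
r^2\le CR\,v^{1/n}\log\frac{2B}v\cdot
\end{equation}
Let $d_x:=d_T(x,\cdot)$. The function $t\mapsto\mu(d_x<t)$ is positive and left-continuous on $(0,\infty)$, and it tends to $0$ as $t\to0$. For $j\ge0$, put
\[
v_j:=2^{-j}v,\qquad r_j:=\sup\{t\in(0,r]:\ \mu(d_x<t)\le v_j\}.
\]
Then $r_0=r$, $r_j\searrow0$, $\mu(d_x<r_j)\le v_j$ and $\mu(d_x\le r_{j+1})\ge v_j/2$. Consider
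\[
\chi_j:=\min\{(r_j-d_x)_+,\ r_j-r_{j+1}\}.
\]
It vanishes outside $\{d_x<r_j\}$ and satisfies
\begin{equation}\label{eq-chij}
|\nabla\chi_j|\le\mathbf 1_{\{d_x<r_j\}}\ \text{ a.e.},\qquad\|\chi_j\|_{2^*}^2\ge(r_j-r_{j+1})^2(v_j/2)^{1-1/n}.
\end{equation}
In particular $\|\nabla\chi_j\|_s^2\le v_j^{1-1/\lambda}$. We apply \eqref{eq-half} with $\lambda:=\log(2B/v_j)>1$. Since $(B/v_j)^{1/\lambda}\le e$, we obtain
\[
(r_j-r_{j+1})^2\le CR\,v_j^{1/n}\log\frac{2B}{v_j}\cdot
\]
Taking square roots and summing over $j$ proves \eqref{eq-implicit}.

If two points are at distance $2r$, then the two balls of radius $r$ centered at them are disjoint, and one of them has measure at most $1/2$. Since $v^{1/n}\log(2B/v)\le C\log(2B)$ for $0<v\le1$, the diameter bound follows from \eqref{eq-implicit}. In turn, it shows that \eqref{eq-implicit} also holds when $v>1/2$ and $r\le\diam(\widehat X,d_T)$.

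It remains to invert \eqref{eq-implicit}. Put $y:=2Bv^{-1/n}\ge2$. Since $\log(2B/v)\le n\log y$, we have
\[
\frac{r^2}R\le Cv^{1/n}\log y=2CB\,\frac{\log y}{y}\le\frac{2CB}{\sqrt y}\cdot
\]
Thus $\log y\le C'\log(2+BR/r^2)$. Inserting this in the first inequality gives the second estimate in \eqref{eq-main}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor-GH} and \ref{cor-family}]
In Corollary \ref{cor-GH}, \eqref{eq-main} bounds the diameter and, for each $r>0$, the number of disjoint balls of radius $r$. These bounds depend only on $n,d,p,A,B$ and $r$. So the spaces are compact, and Gromov's precompactness criterion applies. For Corollary \ref{cor-family}, take $Z=\mathcal X$ and $K=\pi^{-1}(\overline{S^\circ})$ in Theorem \ref{thm-main}. The volume $V_{X_t}$ is constant on $S^\circ$ by Stokes' theorem, and a ball whose radius exceeds the diameter has measure $1$.
\end{proof}

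\section{Optimality of the estimates}\label{sec-optimal}

Let $\omega_1$ and $\omega_2$ be the Fubini-Study forms of $\PP^1$ and $\PP^{n-1}$, with affine coordinates $z$ and $w$. Under the Segre embedding of $\PP^1\times\PP^1\times\PP^{n-1}$ in $\PP^{4n-1}$, the form $\omega_\FS$ restricts to the sum of the Fubini-Study forms of the factors. With $t:=\log|z|^2$, we have
\[
dt\wedge\dc t=\frac{dt\wedge d\arg z}{2\pi},\qquad\omega_1=\sigma_0(t)\,dt\wedge\dc t,\qquad\sigma_0(t):=\frac{e^t}{(1+e^t)^2}\ge\frac{e^{-|t|}}4\cdot
\]
On a fixed manifold, logarithmic losses are produced by radial metrics with a long neck, see \cite{Gr,GSS}. We use a variant of Calabi's ansatz to place such a neck on many components of a degenerating chain.

\begin{proof}[Proof of Theorem \ref{thm-optimal}]
Here $c$ and $C$ depend only on $n$. Put $p':=p/(p-1)$ and $\ell:=p'\log(2B/v)\ge\log2$.

\smallskip
\noindent\emph{The manifold.} For $L>\ell+1$, put
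\[
a_j:=e^{jL/2},\qquad F(z):=\prod_{j=1}^{2m-1}\frac{z-a_j}{z+a_j}\cdot
\]
Embed $X:=\PP^1\times\PP^{n-1}$ by $(z,w)\mapsto(z,F(z),w)$. Then $\omega_X=\beta+\omega_2$, where $\beta:=\omega_1+F^*\omega_1$ has mass $2m$. So $V_X=2nm$. Write $\beta=b(z)\,dt\wedge\dc t$, and note that $b\ge\sigma_0(t)$. For $j\ge1$, the map $\zeta\mapsto F(a_j\zeta)$ converges locally uniformly on $\CC^*$ as $L\to\infty$. Its limit is $\pm(\zeta-1)/(\zeta+1)$, which preserves $\omega_1$. We can therefore fix $L$ so large that
\begin{equation}\label{eq-b}
b\ge\tfrac18e^{-|t-jL|}\qquad\text{for }|t-jL|\le\ell+1,\quad0\le j\le2m-1 .
\end{equation}

\smallskip
\noindent\emph{The current.} Fix a smooth probability density $\xi$ on $\R$ supported in $[0,1]$. Define the probability densities
\[
\sigma_1(t):=\frac1{m\ell}\sum_{j=0}^{m-1}\xi\Big(\frac{t-jL}\ell\Big),\qquad\sigma_2(t):=\frac1m\sum_{j=m}^{2m-1}\xi(t-jL),
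\]
\[
\sigma:=\frac v{2m}\,\sigma_0+\frac v2\,\sigma_1+\Big(1-\frac v2-\frac v{2m}\Big)\sigma_2 .
\]
Put $Q(t):=\int_{-\infty}^t\sigma$ and $\phi(t):=\int_{-\infty}^tQ^{1/n}$. Then $0<\phi'<1$ and $\phi''>0$. For small $\varepsilon>0$, put $t_\varepsilon:=t+\varepsilon\log(1+|w|^2)$ and
\[
T:=\ddc\phi(t_\varepsilon)=\phi''(t_\varepsilon)\,dt_\varepsilon\wedge\dc t_\varepsilon+\varepsilon\phi'(t_\varepsilon)\,\omega_2 .
\]
This is a K\"ahler form on $U_T:=\CC^*\times\CC^{n-1}$. The function $\phi(t_\varepsilon)-\log(1+|z|^2)-\varepsilon\log(1+|w|^2)$ is bounded above. So $T$ extends to a closed positive current on $X$ in the class of $\omega_1+\varepsilon\omega_2$, and $A_T=1+2m(n-1)\varepsilon\le2$ for small $\varepsilon$. Since $n(\phi')^{n-1}\phi''=\sigma$, we get
\[
\mu_T=\sigma(t_\varepsilon)\,dt\wedge\dc t\wedge\omega_2^{n-1},\qquad f_T=\frac{2m\,\sigma(t_\varepsilon)}{b}\cdot
\]

\smallskip
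\noindent\emph{The density.} As $\varepsilon\to0$, $f_T$ converges pointwise to $f_0:=2m\sigma(t)/b$. Since $\sigma/\sigma_0$ is bounded, $f_T$ is at most $(1+|w|^2)^\varepsilon$ times a constant independent of $\varepsilon$. The function $(1+|w|^2)^{1/2}$ is $\nu_X$-integrable, so the convergence also holds in $L^p(\nu_X)$. By $b\ge\sigma_0$ and \eqref{eq-b}, the terms of $f_0$ coming from $\sigma_0$ and $\sigma_2$ are bounded by $C$. The term coming from $\sigma_1$ is bounded by $Cve^\ell$ and has integral $v/2$. Hence
\[
\|f_0\|_{L^p(\nu_X)}\le C+v^{1/p}(Cve^\ell)^{1/p'}\le C+Cve^{\ell/p'}\le CB ,
\]
and $\|f_T\|_{L^p(\nu_X)}\le CB$ for small $\varepsilon$.

\smallskip
\noindent\emph{The ball.} Put $t_*:=(m-1)L+\ell$ and $r:=\int_0^{t_*}\sqrt{\phi''}$, and choose $x$ with $t_\varepsilon(x)=0$. The function $u:=\int_0^{t_\varepsilon}\sqrt{\phi''}$ satisfies $du\wedge\dc u\le T$, so it is $1$-Lipschitz for $d_T$. Hence $r\le\diam(\widehat X,d_T)$ and $B_T(x,r)\cap U_T\subset\{t_\varepsilon<t_*\}$. The latter set has measure $Q(t_*)\le v$. On $[0,t_*]$ we have
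\[
\phi''=\frac1nQ^{1/n-1}\sigma\ge\frac1{2n}\,v^{1/n}\sigma_1 .
\]
Since $\int_0^{t_*}\sqrt{\sigma_1}=\sqrt{m\ell}\int\sqrt\xi$, we conclude that $r^2\ge c\,m\ell\,v^{1/n}$, as required.

When $v=1$, we can use instead $T:=\sigma(t)\,dt\wedge\dc t+\varepsilon\omega_2$. This is a smooth K\"ahler form on $X$, because $\sigma$ is a positive multiple of $\sigma_0$ for large $|t|$. It lies in the same class, its density is $f_0$, and its diameter is at least $\int\sqrt\sigma\ge c\sqrt{m\ell}$.
\end{proof}

These examples reverse \eqref{eq-implicit} up to a dimensional constant. They also reverse the second inequality of \eqref{eq-main}. Indeed, they satisfy $r^2/R\ge c\,v^{1/n}\log(2B/v)$. This implies $\log(2+BR/r^2)\le C\log(2B/v)$, so the lower bound in \eqref{eq-main} is at least $c\,v$.

We next show that both inequalities of \cite[Theorem 1.2]{NV} lose their uniformity in the simplest reducible degeneration.

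\begin{proposition}\label{prop-failure}
For $0<|a|<1$, let $X_a\subset\PP^1\times\PP^1\times\PP^{n-1}$ be the closure of $\{z_1z_2=a\}$. For $0<v\le1$, let $T$ be the K\"ahler form $v\,\omega_1(z_1)+\omega_1(z_2)+\omega_2$ on $X_a$. Then $V_{X_a}=2n$, $A_T\le2n$ and $f_T\le2$. For any $q>1$, neither of the inequalities
\[
\|u-\overline u\|_2^2\le C\|\nabla u\|_2^2,\qquad\|u\|_{2q}^2\le C\big(\|\nabla u\|_2^2+\|u\|_2^2\big)
\]
holds for all Lipschitz functions $u$ with a constant independent of $a$ and $v$.
\end{proposition}

\begin{proof}
The first assertions follow from $T\le\omega_{X_a}$ and $V_T=n(1+v)$. Write $\log|a|^2=-3L$ and $t=\log|z_1|^2$. Let $u$ be equal to $0$ for $t\le-2L$, equal to $1$ for $t\ge-L$, and affine in $t$ in between. Then $\|\nabla u\|_2^2=1/((1+v)L)$, which tends to $0$ as $a\to0$. At the same time $\int u^kd\mu_T\to v/(1+v)$ for every $k>0$. This contradicts the first inequality, and it contradicts the second one when $v$ is small.
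\end{proof}

\section{\texorpdfstring{$L^1\log L^p$}{L1 log Lp}-condition and general densities}\label{sec-entropy}

Since Proposition \ref{prop-weighted} holds for any density, the method is not tied to $L^p$-norms. For $T\in\W(X)$ and $t>0$, put
\[
\tau(t):=\mu_T(f_T>e^t)+e^{-t}.
\]

\begin{theorem}\label{thm-general}
There is a structural constant $C$ such that, for every $T\in\W(X)$, every $x\in\widehat X$ and every real number $0<r\le\diam(\widehat X,d_T)$,
\begin{equation}\label{eq-general}
r\le C\sqrt{V_XA_T}\int_0^\infty\min\big\{\mu_T(B_T(x,r)),\tau(t)\big\}^{\frac1{2n}}\,\frac{dt}{\sqrt t}\cdot
\end{equation}
In particular, if $p>n$ and $\int(1+\log^+f_T)^p\,d\mu_T\le E^p$, then
\[
\diam(\widehat X,d_T)^2\le C_pV_XA_TE\qquad\text{and}\qquad\mu_T\big(B_T(x,r)\big)\ge\Big(\frac{r^2}{C_pV_XA_TE}\Big)^{\frac{np}{p-n}},
\]
where $C_p$ depends only on $n$, $p$ and $C$.
\end{theorem}

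The exponent $2np/(p-n)$ of $r$ is the endpoint of the range in \cite[Section 8]{NV}. For smooth K\"ahler forms on a fixed manifold, it was obtained in \cite{ZZ2}, where its optimality is also discussed. For diameter bounds under Orlicz conditions on a fixed manifold, see \cite{GGZ,LZ}.

\begin{proof}
For $0<v\le1/2$, put $I(v):=\int_0^\infty\min\{v,\tau(t)\}^{1/2}t^{-1/2}dt$. Let $\chi$ be a bounded locally Lipschitz function on $U_T$ with $|\nabla\chi|\le1$, and assume that $\Omega:=\{\chi\ne0\}$ has measure at most $v$. We claim that
\begin{equation}\label{eq-I}
\|\chi\|_{2^*}\le C\sqrt{V_XA_T}\;I(v).
\end{equation}
We may assume that $I(v)<\infty$. Let $D$ be given by Proposition \ref{prop-weighted}. Then
\[
\mu_T(D\ge2t)\le\mu_T(f_T>e^t)+e^t\,\nu_X(D\ge2t)\le C\tau(t).
\]
Put $a_i:=\min\{v,\tau(2^i)\}$ for $i\ge0$. Let $\Omega_0:=\Omega\cap\{D<4\}$, and $\Omega_i:=\Omega\cap\{2^{i+1}\le D<2^{i+2}\}$ for $i\ge1$. Then $\mu_T(\Omega_i)\le Ca_i$ for all $i$; for $i=0$ this holds because $a_0\ge v/e$. Since $\tau$ is decreasing, $J:=\sum_i(2^ia_i)^{1/2}\le CI(v)$. The function
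\[
\kappa(t):=J^{-1}\sum_{i\ge0}(2^{-i}a_i)^{1/2}e^{-t/2^i}
\]
is a continuous probability density on $[0,\infty)$, and $\kappa(D)\ge e^{-4}J^{-1}(2^{-i}a_i)^{1/2}$ on $\Omega_i$. Hence $\int_\Omega\kappa(D)^{-1}d\mu_T\le CJ^2$. As $\nabla\chi=0$ almost everywhere outside $\Omega$, \eqref{eq-weighted} gives \eqref{eq-I}.

Assume now that $v:=\mu_T(B_T(x,r))\le1/2$. If $n=1$, then \eqref{eq-general} is \eqref{eq-I} for $\chi=(r-d_x)_+$. If $n\ge2$, we apply \eqref{eq-I} to the functions $\chi_j$ in \eqref{eq-chij} and sum over $j$. This gives
\[
r\le C\sqrt{V_XA_T}\int_0^\infty\sum_{j\ge0}v_j^{\frac1{2n}-\frac12}\min\{v_j,\tau(t)\}^{\frac12}\,\frac{dt}{\sqrt t}\cdot
\]
The terms with $v_j\le\tau(t)$ and those with $v_j>\tau(t)$ form two geometric series, each bounded by $C\min\{v,\tau(t)\}^{1/(2n)}$. This proves \eqref{eq-general} for $v\le1/2$. As in the proof of Theorem \ref{thm-main}, the diameter is then at most twice the right-hand side evaluated at $v=1/2$. This covers the case $v>1/2$.

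Under the entropy bound we have $E\ge1$, and Chebyshev's inequality gives $\tau(t)\le C_p(E/t)^p$. Splitting the integral in \eqref{eq-general} at $t=Ev^{-1/p}$, we obtain $r^2\le C_pV_XA_TE\,v^{1/n-1/p}$. Both remaining assertions follow.
\end{proof}

\end{document}
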